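\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sums of non-linear self-conformal sets]{On sums and stable intersections of non-linear self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ and $K'$ be attractors of $C^4$ iterated function systems on the line with $\dim K+\dim K'>1$. We prove that
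\[
K+K'=\overline{\operatorname{int}(K+K')}
\]
whenever the first system is totally non-projective and the second is totally non-linear. For real-analytic systems, this means that the first is not conjugate to a system of M\"obius maps and the second is not conjugate to a system of affine maps. Under the same hypotheses, $K$ and $K'+t$ intersect stably for a dense set of $t\in K-K'$. Thus the conclusion of Palis' conjecture, which Moreira and Yoccoz proved for generic pairs, holds for every pair satisfying an explicit condition on each set separately.
\end{abstract}

\maketitle

\section{Introduction}

Let $K,K'\subset\R$ be self-conformal sets whose Hausdorff dimensions satisfy
\begin{equation}\label{eq-super}
\dim K+\dim K'>1 .
\end{equation}
Unless the two sets resonate, $K+K'$ should be large. This can mean three things, each stronger than the previous one: the sum has dimension one, it has positive Lebesgue measure, or it contains an interval. For non-linear sets, the first statement is known by work of Moreira \cite{Mor23} and Py\"or\"al\"a \cite{Pyo}. The second was recently proved by Algom, Rodriguez Hertz and Wang \cite{ARW26}. The third is the one that Palis \cite{Pal} asked for in his study of homoclinic bifurcations. Moreira and Yoccoz \cite{MY} proved it for generic pairs by a random perturbation, a method which does not decide whether a given pair has the property. Here we prove it for given pairs.

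By a \emph{system} we mean a finite family $\Phi=\{f_i\}_{i\in\Gamma}$ of $C^4$ maps from a compact interval $X$ into its interior, with $0<|f_i'|<1$. No separation condition is imposed. Its attractor is the non-empty compact set $K=\bigcup_if_i(K)$. Write
\[
Nf=f''/f',\qquad Sf=(Nf)'-\tfrac12(Nf)^2
\]
for the non-linearity and the Schwarzian derivative of $f$. For $\theta\in\Gamma^\N$ put $f_k^\theta=f_{\theta_k}\circ\dots\circ f_{\theta_1}$. The limits
\[
N_\theta=\lim_{k\to\infty}Nf^\theta_k,\qquad S_\theta=\lim_{k\to\infty}Sf_k^\theta
\]
exist uniformly on $X$; see Section \ref{sec-prelim}.

\begin{definition}
The system $\Phi$ is \emph{totally non-linear} if $\theta\mapsto N_\theta(x)$ is non-constant for some $x\in K$. It is \emph{totally non-projective} if $\theta\mapsto S_\theta(x)$ is non-constant for some $x\in K$.
\end{definition}

Both conditions are open and dense. The second holds, for instance, if one map of $\Phi$ is affine and another has non-zero Schwarzian derivative at its fixed point.

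\begin{theorem}\label{thm-main}
Let $\Phi$ be a totally non-projective system and $\Psi$ a totally non-linear system, and suppose that their attractors $K$ and $K'$ satisfy \eqref{eq-super}. Then $K+K'$ is the closure of its interior. The same holds for $F(K\times K')$ whenever $F$ is a $C^1$ function whose two partial derivatives do not vanish on $K\times K'$.
\end{theorem}

No relation between the two systems is assumed, and they may be equal. For example, let $1/4<\lambda<1/3$ and let $K$ be the attractor of $x\mapsto\lambda x$ and $x\mapsto1+\lambda(x-1)+\eps(x-1)^2$. Then $K+K$, $K-K$ and $K\cdot K$ contain intervals for \emph{every} small $\eps\neq0$. For analytic systems the hypotheses take the following form.

\begin{corollary}\label{cor-analytic}
Let $\Phi$ and $\Psi$ be real-analytic systems whose attractors satisfy \eqref{eq-super}. Then $K+K'$ is the closure of its interior, unless
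\begin{enumerate}
\item one of the systems is analytically conjugate to a system of affine maps, or
\item both systems are analytically conjugate to systems of M\"obius maps.
\end{enumerate}
\end{corollary}

In (2), a conjugacy is a local diffeomorphism $g:X\to\mathbb{RP}^1$ such that $g\circ f_i=M_i\circ g$ with $M_i$ M\"obius. We do not treat the two excluded classes.

\begin{corollary}\label{cor-julia}
For $c<-2$, let $J_c\subset\R$ be the Julia set of $x^2+c$. If $c,c'<-2$ and $\dim J_c+\dim J_{c'}>1$, then $J_c+\lambda J_{c'}$ is the closure of its interior for every $\lambda\ne0$.
\end{corollary}

The threshold is sharp, since the sum has measure zero when the dimensions add up to less than one.

\subsection{Stable intersections}
The intersections behind Theorem \ref{thm-main} survive perturbations of low regularity, and they have nearly the expected dimension.

\begin{theorem}\label{thm-stable}
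Let $\Phi$ and $\Psi$ be as in Theorem \ref{thm-main}, let $0<\gamma<1$ and let $0<s<\dim K+\dim K'-1$. Then the following holds for a dense set of $t\in K-K'$. If $\tilde t$ is close enough to $t$, and $\tilde K,\tilde K'$ are the attractors of small enough $C^{1+\gamma}$ perturbations of $\Phi,\Psi$, then
\[
\dim\big(\tilde K\cap(\tilde K'+\tilde t)\big)\ge s .
\]
\end{theorem}

Since the hypotheses are dense, this also gives a new proof of the theorem of Moreira and Yoccoz for attractors of iterated function systems. One cannot take $\gamma=0$, by \cite{Mor11}.

\subsection{History}
The classical way of finding an interval in a given sumset is Newhouse's gap lemma \cite{New}, whose thickness hypothesis is much stronger than \eqref{eq-super}. Palis \cite{Pal} conjectured that for generic dynamically defined Cantor sets, the sum either has measure zero or contains an interval. Sannami \cite{San} constructed a smooth example whose difference set has positive measure and empty interior, so some hypothesis is needed. After the work of Palis and Yoccoz \cite{PY}, the conjecture was proved in \cite{MY}. For a version in the complex plane, see \cite{AMZ}.

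For individual pairs, $\dim(K+K')$ was computed under non-linearity or non-resonance assumptions in \cite{Mor23,PS,HS,Pyo}. In particular, \cite{Pyo} shows that an analytic totally non-linear self-conformal set dissonates with every self-conformal set. In \cite{ARW26} it is shown that the convolution of two self-conformal measures is absolutely continuous if their dimensions add up to more than one and one of the systems is totally non-linear. These results have weaker hypotheses than ours, but they do not produce interior points.

We borrow several ideas. Configurations, their renormalization, and the use of a recurrent set come from \cite{MY}. Proposition \ref{prop-decay} is a variant of the $L^1$ estimates of \cite{ARW26}; see also \cite{JS}. Lemma \ref{lem-drift} was suggested by the exponential drift of Benoist and Quint \cite{BQ} and the high entropy method of Einsiedler and Katok \cite{EK}. Proposition \ref{prop-dual} is in the spirit of Hochman's theorem \cite{Hoc}, and for M\"obius systems it is close to a theorem of Hochman and Solomyak \cite{HSo}. The only substantial result which we use without proof is Dolgopyat's spectral gap \cite{Dol,Naud}, in the form given in \cite{BS}.

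\subsection{Proof strategy}
We follow pairs of overlapping cylinders of $K$ and $K'+t$ down the scales, magnifying them to unit size. We must show that this can be continued for ever, for all $t$ in an interval.

{\bf Step 1.} An $L^1$ estimate shows that, outside an exponentially small set of relative positions, a pair of cylinders has the expected supply of descendants $L$ scales later. We use it to define a Markov chain of descendants, which is killed when it meets the exceptional set. The problem is that the descendants of one particular pair might all lie in that set.

{\bf Step 2.} We show that the last digits of two cylinders can be nearly recovered from the first three derivatives of the map which carries one of them to the other. This is Proposition \ref{prop-visible}, and it is where the Schwarzian derivative is needed.

{\bf Step 3.} The main step is Proposition \ref{prop-smooth}: from \emph{every} starting point, the final relative position of the chain is nearly translation invariant at every relevant scale. If it were not, a martingale argument would show that many paths can be traced backwards, with the three derivatives determined to increasing precision. By Step 2 their digits would be determined as well, and there would be too few such paths.

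{\bf Step 4.} By Step 3, a chain which has survived for a bounded number of blocks of $L$ scales is very unlikely to be killed in the next block. Hence the set of configurations with a good chance of survival is recurrent.

\section{Preliminaries}\label{sec-prelim}

The letters $c$ and $C$, and the constants in $O(\cdot)$ and $\asymp$, depend only on the systems and their weights. For a word $I=i_1\dots i_n$ we write $f_I=f_{i_1}\circ\dots\circ f_{i_n}$. The chain rules
\begin{equation}\label{eq-chain}
N(g\circ f)=Nf+f'\cdot(Ng)\circ f,\qquad S(g\circ f)=Sf+(f')^2\cdot(Sg)\circ f
\end{equation}
show that $Nf_k^\theta$ converges in $C^2$, uniformly in $\theta$. They also show that for $\theta=\theta_1\dots\theta_k\theta'$,
\begin{equation}\label{eq-cocycle}
N_\theta=Nf_k^\theta+(f_k^\theta)'\cdot N_{\theta'}\circ f_k^\theta,\qquad S_\theta=Sf_k^\theta+((f_k^\theta)')^2\cdot S_{\theta'}\circ f_k^\theta .
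\end{equation}
An attractor of positive dimension is perfect, and $S_\theta=N_\theta'-\frac12N_\theta^2$. So in our setting total non-projectivity implies total non-linearity.

\begin{lemma}\label{lem-reduce}
Let $\Phi$ be totally non-linear, respectively totally non-projective, and let $0<\alpha<\dim K$. There is a system with the same property which consists of increasing compositions of maps of $\Phi$ with disjoint images, and whose maps $f$ satisfy $\sum_f(\min f')^\alpha\ge1$.
\end{lemma}

\begin{proof}
Let $x,\theta,\theta'$ witness the property. Choose compositions $g_0,\dots,g_3$ with disjoint images, such that $g_0(X)$ is a very short interval containing $x$. Take the maps $g_0$, $g_1\circ f_k^\theta$, $g_2\circ f^{\theta'}_k$ and $g_3\circ f_I$, where $I$ runs through a maximal family of words with disjoint images of length $\asymp\rho$. If one of these maps is decreasing, insert a decreasing map of $\Phi$ immediately to the right of $g_j$. For any $\alpha'<\dim K$ and small $\rho$ there are at least $\rho^{-\alpha'}$ words $I$, which gives the inequality. For large $k$, the limits attached to the constant sequences of the second and third maps are uniformly close to those attached to $\theta$ and $\theta'$. They therefore differ at the fixed point of the first map.
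\end{proof}

Until the end of Section \ref{sec-recurrent} we make the following assumptions. The systems $\Phi=\{f_i\}$ and $\Psi=\{h_j\}$ act on $[0,1]$ by increasing maps with disjoint images. The first is totally non-projective and the second is totally non-linear. They carry positive probability vectors with
\[
p_i\le(\min f_i')^\alpha,\qquad q_j\le(\min h_j')^\beta,\qquad \alpha,\beta\in(0,1),\qquad\sigma:=\alpha+\beta-1>0 .
\]
Random letters are always independent with these laws, and $p_I,q_J$ denote the probabilities of words.

For an increasing function $u$ on $[0,1]$, put $|u|=u(1)-u(0)$ and $\hat u=(u-u(0))/|u|$. By bounded distortion, the maps $\hat f_I$ and their inverses are bounded in $C^4$, and $\|\hat f_{I'I}-\hat f_I\|_{C^1}\le C|f_I|$. Let $\cW_n$ be the set of words with $C_0^{-1}\le2^n|f_I|\le C_0$, where $C_0$ is a large constant. By disjointness, every interval $Y$ of length $r\ge2^{-n}$ satisfies
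\begin{equation}\label{eq-frostman}
\sum\{p_I:\ I\in\cW_n,\ f_I(0)\in Y\}\le Cr^\alpha .
\end{equation}
The same facts hold for $\Psi$, with $\cW'_n$ and $\beta$ in place of $\cW_n$ and $\alpha$.

\subsection{Consequences of non-linearity}

\begin{lemma}\label{lem-nondeg}
The following statements hold, and (1) and (2) also hold for $\Psi$.
\begin{enumerate}
\item There are $\theta,\theta'$ such that $N_\theta-N_{\theta'}$ has no zero in $[0,1]$.
\item If $\theta,\theta'$ are random and independent, then for all $x\in[0,1]$ and $A\in\R^2$,
\[
\E\,\big|A_1(N_\theta-N_{\theta'})(x)+A_2(N'_\theta-N'_{\theta'})(x)\big|\ge c|A| .
\]
\item There is $\kappa_0\in(0,1)$ such that $\PP(S_\theta(x)\in Y)\le Cr^{\kappa_0}$ for all $x\in[0,1]$ and all intervals $Y$ of length $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some difference $N_\theta-N_{\theta'}$ is non-zero at a point of $K$, and hence on the image of some $f^\vartheta_k$. Prefixing $\theta$ and $\theta'$ by $\vartheta_1\dots\vartheta_k$ and using \eqref{eq-cocycle} gives (1).

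For (2), by compactness it suffices to show that $A=0$ whenever $A_1N_\vartheta(x)+A_2N_\vartheta'(x)$ is independent of $\vartheta$. Let $D$ be the difference in (1). For any $\vartheta$, the function $D_k=(f_k^\vartheta)'\cdot D\circ f_k^\vartheta$ is again such a difference, so $A_1+A_2D_k'(x)/D_k(x)=0$. Since $D_k'/D_k\to N_\vartheta$, we get $A_1+A_2N_\vartheta(x)=0$ for all $\vartheta$. By (1), $A=0$.

As in (1), there are two strings of some length $k$ such that $|S_\theta-S_{\theta'}|>c$ everywhere whenever $\theta$ begins with the first and $\theta'$ with the second. Reveal $\theta$ in groups of $k$ letters. As long as $c(f^\theta_{jk})'(x)^2>r$, formula \eqref{eq-cocycle} shows that one of these two choices of the next group excludes $S_\theta(x)\in Y$. This happens for at least $c\log(1/r)-C$ groups, which gives (3).
\end{proof}

\begin{lemma}\label{lem-dolgopyat}
If $u=\hat f_W$ for some word $W$, $x\in[0,1]$ and $\delta\ge2^{-ck}$, then the words $I$ with $k$ letters for which $\log(u\circ f_I)'(x)$ lies in a given interval of length $\delta$ have total probability at most $C\delta$.
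\end{lemma}

\begin{proof}
Let $\mathcal L_b\varphi=\sum_jp_j(f_j')^{ib}\,\varphi\circ f_j$ and $\|\varphi\|_b=\|\varphi\|_\infty+|b|^{-1}\|\varphi'\|_\infty$. Suppose that for every large $k$ there are words $I,I'$ with $k$ letters such that $|Nf_I-Nf_{I'}|\asymp1$ on $K$. Then \cite[Theorem 1.1]{BS} gives $\rho_0<1$ such that
\[
\|\mathcal L_b^k\varphi\|_b\le C\rho_0^k|b|^{1/2}\|\varphi\|_b\qquad\text{for all $k$ and all large $|b|$;}
\]
see also \cite[Theorem 2.8]{ARW23}. The hypothesis holds by Lemma \ref{lem-nondeg}(1). The characteristic function of $\log(u\circ f_I)'(x)$ is $b\mapsto\mathcal L_b^k((u')^{ib})(x)$. Esseen's concentration inequality bounds the probability by $C\delta$ times the integral of its modulus over $|b|\le1/\delta$. This is at most $C\delta(1+\rho_0^k\delta^{-3/2})\le C\delta$.
\end{proof}

\subsection{Test functions}
The next two lemmas will be used together twice. The first says that a measure which is nearly translation invariant at every scale gives little mass to small sets.

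Let $\mathcal Z$ be a measurable space, let $\varphi:\mathcal Z\times\R\to[0,1]$ be measurable and let $0<\nu<1$. Denote by $\varphi_r$ the convolution of $\varphi$, in the real variable $t$, with the Poisson kernel $\mathcal P_r(t)=r/(\pi(t^2+r^2))$. Put
\[
F_r=\log(1+\varphi_r/\nu),\qquad\psi_r=-c_*r\,\partial_tF_r .
\]
Since $|r^i\partial_t^i\mathcal P_r|\le C\mathcal P_r$ for $i\le3$, we can fix the absolute constant $c_*>0$ so that
\begin{equation}\label{eq-psi}
|r^i\partial_t^i\psi_r|\le\min\{1,\varphi_r/\nu\},\qquad i=0,1,2 .
\end{equation}

\begin{lemma}\label{lem-poisson}
Let $\mu$ be a measure of mass at most one on $\mathcal Z\times\R$, let $\eps>0$ and let $0<r_1<r_0$. Suppose that $\int\varphi(z,t)\,dt\le\nu r_0$ for all $z$, and that $\int r\partial_t\psi_r\,d\mu\le\eps$ for all $r\in[r_1,r_0]$. Then
\[
\mu\{\varphi_{r_1}\ge1/4\}\le C\,\frac{1+\eps\log(r_0/r_1)}{\log(1/\nu)} .
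\]
\end{lemma}

\begin{proof}
As a concave function of a harmonic function, $F_r$ is superharmonic in $(t,r)$. So $m(r)=\int F_r\,d\mu$ satisfies $m''(r)\le-\int\partial_t^2F_r\,d\mu\le C\eps/r^2$. Moreover $m(r_0)\le\log2$, and $|m'(r_0)|\le1/r_0$ because $|r\partial_r\mathcal P_r|\le\mathcal P_r$. Integrating twice gives $m(r_1)\le C+C\eps\log(r_0/r_1)$. Finally, $F_{r_1}\ge0$, and $F_{r_1}\ge c\log(1/\nu)$ where $\varphi_{r_1}\ge1/4$.
\end{proof}

Next, let $e_1,e_2,\dots$ be random variables taking finitely many values each. Let $U:[-1,1]\to\R$ be a random function determined by them, with $|U|,|U'|,|U''|\le1$. A \emph{history} is a value $w$ of $(e_1,\dots,e_n)$ of positive probability. Write $U_w=\E[U\mid w]$ and $U_n=\E[U\mid e_1,\dots,e_n]$. Given $\eps,\delta\in(0,1)$ and $l\in\N$, we call $w$ \emph{stable} if
\[
U_w'(0)\ge\eps/2\qquad\text{and}\qquad\E\big[\sup|U_{n+l}-U_n|\ \big|\ w\big]\le\delta .
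\]

\begin{lemma}\label{lem-drift}
\begin{enumerate}
\item If $\E U'(0)\ge\eps$, then with probability at least $\eps/4$ we have $U'(0)\ge\eps/2$ and the history is stable at all but $C(\eps,\delta,l)$ times.
\item Let $w,\tilde w$ be stable. Let $V$ be a function of the $l$ terms following $w$, with $|V|\le\eps/4$. Suppose that the continuations of $w$ and $\tilde w$, with final functions $U$ and $\tilde U$, can be coupled so that their first $l$ terms agree with probability at least $1-\delta$ and $\E|\tilde U(0)-U(V)|\le\delta$. Then an independent copy $V^*$ of $V$ satisfies
\[
\E|V-V^*|\le56\delta/\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The martingale $U_n'(0)$ is bounded by one. By optional stopping, it stays at least $\eps/2$ for ever with probability at least $\eps/2$. Let $Z$ be a finite $\delta/4$-dense subset of $[-1,1]$. Then $\sup|U_{n+l}-U_n|\le\delta/2+\sum_{s\in Z}|U_{n+l}(s)-U_n(s)|$. Orthogonality of martingale increments gives $\sum_n\E|U_{n+l}(s)-U_n(s)|^2\le l$. So the expected number of times at which the second condition fails is bounded in terms of $\delta$ and $l$. This proves (1).

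For (2), let $\chi$ be any function of $l$ terms with values $\pm1$, and let $\tilde\chi$ be its value on the continuation of $\tilde w$. The numbers
\[
\E[\chi U_{\tilde w}(0)],\quad\E[\tilde\chi U_{\tilde w}(0)],\quad\E[\tilde\chi\tilde U(0)],\quad\E[\chi U(V)],\quad\E[\chi U_w(V)]
\]
differ successively by at most $2\delta$, $\delta$, $3\delta$ and $\delta$. The second and fourth bounds follow from stability, after conditioning on the $l$ terms. Hence $\E|U_{\tilde w}(0)-U_w(V)|\le7\delta$, and so $\E|U_w(V)-U_w(V^*)|\le14\delta$. It remains to note that $U_w'\ge\eps/4$ on $[-\eps/4,\eps/4]$.
\end{proof}

\section{On the non-linearity of long compositions}

In this section we show that the distribution of $N_\theta(x)$ has dimension at least $\alpha$. Only total non-linearity is used, so the results also hold for $\Psi$ and $\beta$. The proof is a simple model for that of Proposition \ref{prop-smooth}.

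\begin{proposition}\label{prop-dual}
Let $0<\alpha'<\alpha$. As $\rho\to0$, we have $\PP(N_\theta(x)\in B)\to0$, uniformly in $x\in[0,1]$ and in unions $B$ of at most $\rho^{-\alpha'}$ intervals of length $\rho$.
\end{proposition}

\begin{proof}
Fix $\alpha''\in(\alpha',\alpha)$. We apply Lemma \ref{lem-poisson} to the law of $N_\theta(x)$, with $\varphi=1_B$, $\nu=\rho^{\alpha''-\alpha'}$, $r_1=\rho$ and $r_0=\rho^{1-\alpha''}$. Note that $\varphi_{r_1}\ge1/4$ on $B$. For $r\in[r_1,r_0]$ put $U(s)=\psi_r(N_\theta(x)+rs)$. It suffices to show that, for each fixed $\eps>0$, the inequality $\E U'(0)\ge\eps$ is impossible when $\rho$ is small.

Suppose that it holds. We choose $\eta$ small, then $\delta$ small, and then $l$ large, all independently of $\rho$. Put $x_k=f_k^\theta(x)$ and $D_k=(f_k^\theta)'(x)$, and let $k_0$ be the first index with $D_{k_0}\le r$. Call $\theta_1\dots\theta_{k_0}$ \emph{special} if $\theta$ belongs to the event of Lemma \ref{lem-drift}(1). Each special string has probability at most $r^\alpha$, so there are at least $\eps r^{-\alpha}/4$ of them.

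On that event $\varphi_r(N_\theta(x))\ge\eps\nu/2$, by \eqref{eq-psi}. The function $\varphi_r$ has integral at most $\nu r_0$, and it changes by a bounded factor on intervals of length $r$. So the set $\{\varphi_r\ge\eps\nu/2\}$ is covered by $Cr_0/(\eps r)\le Cr^{-\alpha''}/\eps$ such intervals. Also $Nf_{k_0}^\theta(x)=N_\theta(x)+O(r)$. Sort the special strings by $k_0$, by the set of unstable times $k\le k_0$, and by the values of
\[
Nf^\theta_{k_0}(x)/r,\qquad\log D_{k_0},\qquad x_{k_0}
\]
to accuracy $\eta/2$. This gives at most $r^{-\alpha''+o(1)}$ classes. We obtain a contradiction by showing that the classes have bounded size.

For two strings in a class put $A_k=(\log(\tilde D_k/D_k),\,\tilde x_k-x_k)$. A \emph{$k$-bundle} is a subset of a class in which the letters $\theta_{k+1},\dots,\theta_{k_0}$ are constant and every pair satisfies
\[
|A_k|\le\eta\Delta_k,\qquad\text{where }\Delta_k=|f_{\theta_{k_0}}\circ\dots\circ f_{\theta_{k+1}}|\asymp r/D_k .
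\]
A class is a $k_0$-bundle, and a $0$-bundle has only one element. In a $(k+1)$-bundle the letter $\theta_{k+1}$ is also constant, since $\eta$ is smaller than the gaps between the images of the $f_i$. Therefore $|A_k|\le C\eta\Delta_k$, and the bundle is a union of at most $C$ $k$-bundles. We claim that it is a single $k$-bundle if $k$ is a stable time. As there are boundedly many other times, this will complete the proof.

Continue the first $k$ letters of two strings in the bundle by the same random sequence $\theta'$. By \eqref{eq-cocycle}, the two values of $N_\theta(x)/r$ differ by
\[
V_\infty=\text{const}+\frac{D_k}{r}\Big(A_k\cdot\big(N_{\theta'}(x_k),N'_{\theta'}(x_k)\big)+O(|A_k|^2)\Big).
\]
This is $O(\eta)$ when $\theta'$ begins with $\theta_{k+1}\dots\theta_{k_0}$, by the definition of a class. Hence it is $O(\eta)$ for all $\theta'$. For large $l$, it is within $\delta$ of a function $V$ of the first $l$ letters of $\theta'$, with $|V|\le\eps/4$. Lemma \ref{lem-drift}(2) gives $\E|V_\infty-V_\infty^*|\le58\delta/\eps$. On the other hand, Lemma \ref{lem-nondeg}(2) gives $\E|V_\infty-V_\infty^*|\ge c|A_k|/\Delta_k$, since $\eta$ is small. Thus $|A_k|\le\eta\Delta_k$ if $\delta$ is small enough.
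\end{proof}

Put $\kappa=\sigma\kappa_0/16$. Let $m\in\N$ and $\rho=2^{-m}$. For every $\theta$, the number of indices $k$ for which $I=\theta_k\dots\theta_1$ lies in $\cW_m$ is between $1$ and $C$, and for these
\begin{equation}\label{eq-approx}
N_\theta=Nf_I+O(\rho),\qquad S_\theta=Sf_I+O(\rho^2).
\end{equation}
Call $I\in\cW_m$ \emph{typical at $x$} if
\[
\sum\{p_{\tilde I}:\ \tilde I\in\cW_m,\ |Nf_{\tilde I}(x)-Nf_I(x)|\le r\}\le\rho^{-\kappa}r^\alpha\qquad\text{for all }r\ge\rho .
\]

\begin{corollary}\label{cor-typical}
The sum of $p_I$ over the words $I\in\cW_m$ which are not typical at $x$ tends to zero as $m\to\infty$, uniformly in $x$.
\end{corollary}

\begin{proof}
Suppose that the inequality fails for $r$. Then $r\le C\rho^\kappa$. Let $r'$ be the least integer power of $\rho^{\kappa/2}$ which exceeds $Cr$. By \eqref{eq-approx}, for every $\theta$ corresponding to $I$, the $r'$-neighbourhood of $N_\theta(x)$ has probability at least $c\rho^{-\kappa}r^\alpha\ge(r')^{\alpha-\kappa/3}$. The points with this property are covered by $C(r')^{-\alpha+\kappa/3}$ intervals of length $r'$. Apply Proposition \ref{prop-dual} to each of the boundedly many values of $r'$.
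\end{proof}

\section{Renormalization}

Fix a small $a_0>0$. A \emph{configuration} is a triple $g=(u,v,t)$, where $u=a\hat f_I$ and $v=a'\hat h_J$ for some words $I,J$ and some $a,a'\in[a_0,1]$, and $t\in\R$. It represents the sets $u(K)$ and $v(K')+t$. We call $u,v$ the \emph{shapes}. The space $\cG$ of configurations carries the metric of $C^1\times C^1\times\R$.

Starting from $g$, choose a sequence of random letters for each system. Choose also independent \emph{thresholds} $\omega_1,\omega_2,\dots$, uniform in $[1/4,1/2]$. For $n\ge1$ let $I_n,J_n$ be the shortest prefixes of the two sequences with $2^n|u\circ f_{I_n}|\le\omega_n$ and $2^n|v\circ h_{J_n}|\le\omega_n$. Define $g_0=g$ and $g_n=(u_n,v_n,t_n)$ by
\begin{gather*}
u_n=2^n\big(u\circ f_{I_n}-u(f_{I_n}(0))\big),\qquad v_n=2^n\big(v\circ h_{J_n}-v(h_{J_n}(0))\big),\\
t_n=2^n\big(t+v(h_{J_n}(0))-u(f_{I_n}(0))\big).
\end{gather*}
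This is a Markov chain, which we call the \emph{free process}. The possible values of $g_n$ are the \emph{descendants} of $g$ at time $n$. For $n\ge1$ their shapes have lengths in $[2a_0,1/2]$, if $a_0$ is small.

A \emph{step} is the pair of words, possibly empty, read between two consecutive times. There are finitely many steps. Their probabilities are independent of $t$ and Lipschitz in the shapes, which is the reason for making the thresholds random. We take $C_0$ so large that the words read in $n$ steps always lie in $\cW_n\times\cW_n'$. The probability that they equal $(I,J)$ is at most $p_Iq_J$.

For functions $\psi$ on $\cG$ put
\[
T^n\psi(g)=2^n\,\E_g\psi(g_n),\qquad\|\psi\|_1=\sup_{u,v}\int|\psi(u,v,t)|\,dt ,
\]
and let $\|\psi\|_*$ be the sum of the supremum norm and the Lipschitz constant of $e^{|t|}\psi$. Then $\|T\psi\|_1\le\|\psi\|_1$. Since
\begin{equation}\label{eq-escape}
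|t_n|\ge2^n(|t|-1),
\end{equation}
we also have $\|T\psi\|_*\le C\|\psi\|_*$.

\subsection{An $L^1$ estimate}

\begin{lemma}\label{lem-average}
If $F\ge0$ is a Lipschitz function of the shapes, then for all $g$ and all large $n$,
\[
\E_gF(u_n,v_n)\le Cn\Big(\sup_{u,v}\int_{a_0}^1F(a\hat u,v)\,da+2^{-cn}\operatorname{Lip}F\Big).
\]
\end{lemma}

\begin{proof}
Bound the probability of each possible pair $(I,J)$ by $p_Iq_J$, and fix $J$. Let $\delta=2^{-cn}$ with $c$ small. Write $I=I'W$, where $W$ is the shortest suffix with $|f_W|\le\delta$. These suffixes have total probability at most one, and $I'$ has between $n/C$ and $Cn$ letters. By bounded distortion, $\hat u_n=\hat f_W+O(\delta)$ in $C^1$, and
\[
|u_n|=2^n|f_W|\,(u\circ f_{I'})'(f_W(0))\,(1+O(\delta)).
\]
Fix $W$ and the number of letters of $I'$. By Lemma \ref{lem-dolgopyat}, the words $I'$ which place $|u_n|$ in a given interval of length $\delta$ have total probability at most $C\delta$. Sum over a partition of $[a_0,1]$ into intervals of length $\asymp\delta$.
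\end{proof}

\begin{proposition}\label{prop-decay}
If $\int\psi(u,v,t)\,dt=0$ for all shapes, then $\|T^n\psi\|_1\le C2^{-cn}\|\psi\|_*$.
\end{proposition}

\begin{proof}
Assume that $\|\psi\|_*\le1$, and put $F_n(u,v)=\int|T^n\psi|\,dt$. We first show that
\begin{equation}\label{eq-marstrand}
\int_{a_0}^1F_n(a\hat u,v)\,da\le C2^{-\sigma n/4}.
\end{equation}
Divide $[a_0,1]$ into intervals of length $\asymp\delta=2^{-\sigma n/2}$. On each of them, freeze $a$ in the step probabilities and in the final shape. Along a given sequence of steps this changes the shapes by $O(\delta)$, so the error in $L^1(dt)$ is $O(n\delta)$. What remains has the form
\[
G(a,t)=\sum_w\pi_w\,2^n\psi_w\big(2^n(t+Y_w-aX_w)\big),
\]
where $w$ runs through the sequences of $n$ steps, $\pi_w$ is a probability vector, $z_w=(X_w,Y_w)\in[0,1]^2$, $|\psi_w(t)|\le e^{-|t|}$ and $\int\psi_w=0$.

Let $\Upsilon(a)=\min\{1,(2-|a|)_+\}$. The cross-correlation $\psi_{w,w'}$ of $\psi_w$ and $\psi_{w'}$ has mean zero and decays exponentially. Hence
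\[
\Big|\int\Upsilon(a)\,\psi_{w,w'}\big(2^n(Y-aX)\big)\,da\Big|\le C\big(1+2^n|(X,Y)|\big)^{-2}.
\]
Indeed, use the decay if $|Y|\ge4|X|$, and otherwise use the mean zero and the fact that $\Upsilon$ is Lipschitz. By \eqref{eq-frostman} and $\sigma<1$,
\[
\iint\Upsilon(a)G(a,t)^2\,da\,dt\le C2^n\sum_{w,w'}\frac{\pi_w\pi_{w'}}{(1+2^n|z_w-z_{w'}|)^2}\le C2^{-\sigma n}.
\]
The mass of $G$ on $|t|>2$ is doubly exponentially small. By the Cauchy--Schwarz inequality, the left side of \eqref{eq-marstrand} is therefore at most $Cn\delta+C\delta^{-1/2}2^{-\sigma n/2}$. This proves \eqref{eq-marstrand}.

Now $F_{n+n'}\le\E F_{n'}(u_n,v_n)$ and $\operatorname{Lip}F_{n'}\le C^{n'}$. Apply Lemma \ref{lem-average} and \eqref{eq-marstrand}, taking $n'$ to be a small multiple of $n$.
\end{proof}

Put $\zeta(t)=\frac12e^{-|t|}$ and $Z_n=T^n\zeta$. Applying the proposition to $T\zeta-\zeta$ gives
\begin{equation}\label{eq-cauchy}
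\|Z_n-Z_{n'}\|_1\le C2^{-c\min\{n,n'\}}.
\end{equation}
Each $Z_n$ is bounded by a multiple of $\zeta$, so it follows that
\begin{equation}\label{eq-ui}
\tau(M):=\sup_n\|(Z_n-M\zeta)_+\|_1\to0\qquad\text{as }M\to\infty .
\end{equation}
Suppose that $\bar\psi=\int\psi\,dt$ takes values in $[A_1,A_2]$. Applying the proposition to $\psi-\bar\psi\zeta$ gives
\begin{equation}\label{eq-equi}
A_1Z_n-\mathrm{err}\le T^n\psi\le A_2Z_n+\mathrm{err},\qquad\|\mathrm{err}\|_1\le C2^{-cn}\|\psi\|_*,
\end{equation}
where $\mathrm{err}=|T^n(\psi-\bar\psi\zeta)|$.

\subsection{Recovering the last digits}
Let $m\in\N$ and $\rho=2^{-m}$. For $x,y\in[0,1]$ and $\lambda>0$ put
\[
\Lambda_1(I,J)=Nh_J(y)-\lambda Nf_I(x),\qquad\Lambda_2(I,J)=Sh_J(y)-\lambda^2Sf_I(x).
\]
With $\Upsilon$ as above, define
\[
\Omega(I,J,x,y,\lambda)=\sum_{\tilde I\in\cW_m,\ \tilde J\in\cW_m'}p_{\tilde I}q_{\tilde J}\prod_{i=1}^2\Upsilon\Big(\frac{\Lambda_i(\tilde I,\tilde J)-\Lambda_i(I,J)}{m\rho^i}\Big).
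\]
This is the weight of the pairs which $\Lambda_1$ and $\Lambda_2$ cannot distinguish from $(I,J)$. For a time $n\ge m$ of the free process, let $(I,J)$ be the words read between $n-m$ and $n$, and let $(I^+,J^+)$ be those read between $n$ and $n+3m$. Put $x=f_{I^+}(0)$, $y=h_{J^+}(0)$, $\lambda=v_n'(y)/u_n'(x)$ and
\[
\Theta_n=\min\{1,\ \rho^{-1-\kappa}\,\Omega(I,J,x,y,\lambda)\}.
\]

\begin{proposition}\label{prop-visible}
We have $\E_g\Theta_{m^2+m}\to0$ as $m\to\infty$, uniformly in $g$.
\end{proposition}

\begin{proof}
Let $I$ be typical at $x$ and let $J$ be typical at $y$. We first estimate the integral of $\Omega$ over $\lambda\asymp1$. For a pair $(\tilde I,\tilde J)$ put
\[
D_1=\max\{\rho,\ |Nf_{\tilde I}-Nf_I|(x),\ |Nh_{\tilde J}-Nh_J|(y)\},\qquad D_2=|Sf_{\tilde I}-Sf_I|(x).
\]
The pair contributes only on a set of $\lambda$ of measure at most $Cm\min\{\rho/D_1,\rho^2/D_2\}$. There are three cases.
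\begin{itemize}
\item The pairs with $D_2\ge\rho^{1/2}$ contribute at most $Cm\rho^{3/2}$.
\item The pairs with $D_2<\rho^{1/2}$ have weight at most $C\rho^{\kappa_0/2}$, by Lemma \ref{lem-nondeg}(3) and \eqref{eq-approx}. Those among them with $D_1\ge\rho^{\kappa_0/4}$ contribute at most $Cm\rho^{1+\kappa_0/4}$.
\item The pairs with $D_1\le r$ have weight at most $\rho^{-2\kappa}r^{1+\sigma}$. Summing over dyadic $r$, those with $D_1<\rho^{\kappa_0/4}$ contribute at most $Cm\rho^{1-2\kappa+\sigma\kappa_0/4}$.
\end{itemize}
Since $\kappa=\sigma\kappa_0/16$, we obtain $\int\Omega\,d\lambda\le Cm\rho^{1+2\kappa}$.

Condition on the shapes $(u,v)$ at time $m^2$. By Corollary \ref{cor-typical}, the conditional expectation of $\Theta_{m^2+m}$ is at most $o(1)+F(u,v)$, where
\[
F(u,v)=\rho^{-1-\kappa}\sum p_Ip_{I^+}q_Jq_{J^+}\,\Omega\Big(I,J,x,y,\frac{(v\circ h_J)'(y)}{(u\circ f_I)'(x)}\Big).
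\]
The sum is over $I^+\in\cW_{3m}$ and $J^+\in\cW'_{3m}$, and over the words $I,J$ which are typical at $x=f_{I^+}(0)$ and $y=h_{J^+}(0)$. We have $\int F(a\hat u,v)\,da\le Cm\rho^\kappa$ and $\operatorname{Lip}F\le C\rho^{-4}$. Now apply Lemma \ref{lem-average} with $n=m^2$.
\end{proof}

\section{A recurrent set of configurations}\label{sec-recurrent}

The aim of this section is the following statement.

\begin{proposition}\label{prop-recurrent}
Let $0<s<\sigma$. There are $n\in\N$, $\eps_*>0$ and a set $\cR\subset\cG\cap\{|t|\le2\}$ with the following properties.
\begin{enumerate}
\item For all shapes $u,v$ there is $t$ with $(u,v,t)\in\cR$.
\item Every configuration within distance $\eps_*$ of $\cR$ has at least $2^{sn}$ descendants in $\cR$ at time $n$ for which the intervals $f_{I_n}([0,1])$ are pairwise disjoint.
\end{enumerate}
\end{proposition}

The parameters below are chosen in the order
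\[
\eps_0,\quad k,\quad\eps,\quad M,\quad m,\quad\eta,\quad\delta,\quad l,\quad L .
\]
The constants $c,C$ do not depend on them. The notation $o(1)$ refers to $L\to\infty$ with the other parameters fixed.

\subsection{The killed chain}
Let $L_0=\lfloor\eps_1L\rfloor$, where $\eps_1$ is small in terms of $\eps_0$. Put
\[
H_0=\min\{(Z_{L_0}-\tfrac1{20})_+,\ \zeta\},\qquad H_n=T^nH_0\le Z_n .
\]
By \eqref{eq-escape}, these functions vanish for $|t|>2$, and $Z_{L_0}$ has mass $o(1)$ there. Fix $M_0\ge1$ with $\tau(M_0)\le1/4$. Integrating
\[
Z_{L_0}\le\tfrac1{20}+M_0H_0+(Z_{L_0}-M_0\zeta)_+
\]
over $|t|\le2$ shows that $\int H_0\,dt\ge c_0:=1/(2M_0)$ for all shapes. Put also
\[
\Xi(g)=2^{m^2+4m}\,\E_g\big[\Theta_{m^2+m}\,\zeta(t_{m^2+4m})\big].
\]
Then $\|\Xi\|_*<\infty$, and $\|\Xi\|_1\to0$ as $m\to\infty$ by Proposition \ref{prop-visible}.

Let $\cE$ be the sum of the following functions, where $\ell$ runs through the integers in $[\eps_0L,(1-\eps_0)L]$:
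\begin{itemize}
\item $|Z_L-Z_{L_0}|$, $|Z_\ell-Z_{L_0}|$ and $T^\ell|Z_{L-\ell}-Z_{L_0}|$;
\item the error terms in \eqref{eq-equi} for $T^LH_0$, $T^\ell(Z_{L_0}-M\zeta)_+$ and $T^\ell\Xi$.
\end{itemize}
By \eqref{eq-cauchy}, \eqref{eq-equi} and the choice of $\eps_1$, there is $c_1\in(0,1)$, depending on $\eps_0$ but not on the later parameters, such that for large $L$
\begin{equation}\label{eq-error}
\|\cE\|_1\le2^{-c_1L},\qquad\|\cE\|_*\le C^L .
\end{equation}
Define
\[
\xi=\min\{1,\ (2-L\cE)_+,\ (40Z_{L_0}-1)_+\}.
\]
Where $\xi>0$ we have $\cE<2/L$ and $Z_{L_0}>1/40$, and hence $H_L\ge c_0Z_{L_0}/2$. So at such points, and for $\ell$ as above,
\begin{equation}\label{eq-alive}
\begin{gathered}
\max\{1,Z_\ell,Z_L\}\le CH_L,\qquad T^\ell\Xi\le\big(C\|\Xi\|_1+o(1)\big)H_L,\\
T^\ell(Z_{L-\ell}-M\zeta)_+\le\big(C\tau(M)+o(1)\big)H_L .
\end{gathered}
\end{equation}

We use two sub-Markov operators, each of which advances the time by a \emph{block} of $L$ steps:
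\[
P\psi=\xi\,\frac{T^L(H_0\psi)}{H_L},\qquad Q\psi=\frac{T^L(\zeta\psi)}{\max\{1,Z_L\}} .
\]
By \eqref{eq-alive}, $P\le CQ\le CT^L$ on non-negative functions. Under $P$, the chain is killed at the start of the block with probability $1-\xi(g)$. If it is not killed, it completes the block, and its first $\ell$ steps have density
\begin{equation}\label{eq-density}
\xi(g)\,2^\ell H_{L-\ell}(g_\ell)/H_L(g)
\end{equation}
with respect to the free process. We realize $k$ blocks of this chain by weighting the letters and thresholds of the free process with the product of the $k$ block densities. Each of these is at most $C2^L$. The weight does not involve the thresholds $\omega_n$ with $L\nmid n$.

The probability of each sequence of steps in a block of $P$ or $Q$ is Lipschitz in $g$ with constant $C^L$, and there are at most $C^L$ sequences. The same is true for the remainder of a block of $P$ started at a point with $H_{L-\ell}\ge2^{-m}$. We fix an integer $k_1$, depending only on the systems and their weights, such that for large $L$
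\begin{equation}\label{eq-lip}
\text{these laws (in total variation) and $\cE$ are Lipschitz with constant $2^{(k_1-1)L}$.}
\end{equation}
The operator $Q$ is introduced because it satisfies a sharper estimate in $t$. Changing $t$ by $z2^{-L}$ changes the probability of each sequence of steps by a factor of at most $e^{2|z|}$.

Call a time $n=iL+\ell$ of the $P$-chain \emph{good} if $2\eps_0L\le\ell\le(1-2\eps_0)L$ and
\begin{enumerate}
\item[(G1)] $H_{L-\ell}(g_n)\ge2^{-\sigma m/2}$;
\item[(G2)] $T^m(Z_{L-\ell-m}-M\zeta)_+(g_n)\le H_{L-\ell}(g_n)/20$;
\item[(G3)] $\Theta_n<1$;
\item[(G4)] $\omega_n$ is at distance at least $1/L$ from $2^n|u_0\circ f_I|$ and $2^n|v_0\circ h_J|$, for all prefixes $I,J$ of the two sequences of letters.
\end{enumerate}

\begin{lemma}\label{lem-good}
Let $\eps'>0$. If $M$ is large, then $m$ is large, and then $L$ is large, the following hold for every starting point.
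\begin{enumerate}
\item Let $n=iL+\ell<kL$ with $2\eps_0L\le\ell\le(1-2\eps_0)L$. The probability that the chain completes $k$ blocks and $n$ is not good is at most $\eps'$.
\item Suppose that $n$ is good and $m\le l\le\eps_0L$. Run the chain afresh from $g_n$, and let $J$ be the $\Psi$-word read in $l$ steps. Then $h_J(0)$ lies in any given interval of length $2^{-m}$ with probability at most $1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $g_{iL}$ and use \eqref{eq-alive} and \eqref{eq-density}. Since $H_{L-\ell}$ vanishes for $|t|>2$, (G1) fails with probability at most $C2^{-\sigma m/2}Z_\ell/H_L\le C2^{-\sigma m/2}$. Next, (G2) fails with probability at most
\[
20\,T^{\ell+m}(Z_{L-\ell-m}-M\zeta)_+/H_L\le C\tau(M)+o(1).
\]
Since $H_j\le M\zeta+(Z_j-M\zeta)_+$, (G3) fails with probability at most
\[
\frac{MT^{\ell-m^2-m}\Xi+T^{\ell+3m}(Z_{L-\ell-3m}-M\zeta)_+}{H_L}\le CM\|\Xi\|_1+C\tau(M)+o(1).
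\]
Finally, $\omega_n$ is still uniform and independent of the letters, so (G4) fails with probability $O(1/L)$. This proves (1).

For (2), it is enough to consider the word read in $m$ steps and an interval of length $C2^{-m}$. Bound $H_{L-\ell-m}$ as above. The term $(Z_{L-\ell-m}-M\zeta)_+$ contributes at most $1/20$, by (G2). By \eqref{eq-frostman} and (G1), the term $M\zeta$ contributes at most $CM2^{m}2^{-\alpha m}2^{-\beta m}2^{\sigma m/2}=CM2^{-\sigma m/2}$.
\end{proof}

\subsection{Translation invariance at every scale}

\begin{proposition}\label{prop-smooth}
There are $\eps_0>0$ and $k\in\N$ such that for every $\eps\in(0,1)$ one can choose $M$ and $m$ with the following property for all large $L$. Let $2^{-k_1L}\le r\le1/L$. Let $\psi:\cG\to\R$ be $2^{k_1L}$-Lipschitz in the shapes, with $|r^i\partial_t^i\psi|\le1$ for $i=0,1,2$. Then
\[
P^kQ^{k_1}(r\partial_t\psi)(g)<\eps\qquad\text{for every }g\in\cG .
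\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails at $g$. From $g$, run $k$ blocks of $P$ and then $k_1$ blocks of $Q$, ending at time $n_*=(k+k_1)L$. Put $U(s)=\psi(u_{n_*},v_{n_*},t_{n_*}+rs)$, and $U=0$ if the chain is killed. Then $\E U'(0)\ge\eps$.

We apply Lemma \ref{lem-drift} to the sequence of steps, counting each block of $Q$ as one term. Call a time in $[0,kL)$ \emph{bad} if it is not good or if the history at that time is not stable. By Lemmas \ref{lem-drift}(1) and \ref{lem-good}(1) and Markov's inequality, the following event $\mathcal A$ has probability at least $\eps/8$. The chain completes $k$ blocks, a proportion at most $6\eps_0$ of all times are bad, and a proportion at most $6\eps_0$ of the multiples of $m$ are bad. We will show that in fact $\PP(\mathcal A)=o(1)$.

\medskip
\noindent\emph{Bundles.} Put
\[
\varsigma=2^{-3k_1L},\qquad\Delta_n=r2^{n-n_*},\qquad n_0=(k-8k_1)L,\qquad n_1=\lfloor kL/2\rfloor .
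\]
Thus a translation by $\Delta_n$ at time $n$ becomes a translation by $r$ at the end. For $n_1\le n\le n_0$, let $b(n)$ be the largest multiple of $m$ not exceeding $n-\frac25\log_2(1/\Delta_n)$. It is positive if $k$ is large. The lag $j=n-b(n)$ satisfies
\begin{equation}\label{eq-lag}
2^{-j}\le\varsigma,\qquad2^{-3j}=o(\Delta_n),\qquad2^{2j}\Delta_n=o(1).
\end{equation}

Consider a path in $\mathcal A$ and a time $n\le n_0$. Let $x_n,y_n$ be the images of $0$ under the words read between $n$ and $kL$, and put $G_n=u_n^{-1}\circ(v_n+t_n)$. The points $x_n,y_n$ are bounded away from $0$ and $1$, and
\begin{equation}\label{eq-value}
v_n(y_n)+t_n-u_n(x_n)=2^{n-kL}t_{kL},\qquad|t_{kL}|\le2 .
\end{equation}
So $G_n$ is defined on a neighbourhood of $y_n$ of fixed size. There it is bounded in $C^4$, with $G_n'\asymp1$. If $(I,J)$ are the words read between $b$ and $n$, where $b\le n$, then
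\begin{equation}\label{eq-conj}
G_b\circ h_J=f_I\circ G_n\qquad\text{near }y_n .
\end{equation}

Let $n_1\le n\le n_0$. Two paths in $\mathcal A$ are \emph{$n$-close} if they read the same words between $b(n)$ and $n$, they read the same words between $n$ and $kL$, and their configurations at time $kL$ are within distance $\varsigma$. We mark the second path with a tilde, and put
\[
d_n=\Delta_n^{-1}\max_{1\le i\le3}\big|\tilde G_n^{(i)}(y_n)-G_n^{(i)}(y_n)\big| .
\]
An \emph{$n$-bundle} is a set of paths any two of which are $n$-close with $d_n\le\eta$. Its \emph{weight} is $p_Iq_J$, where $(I,J)$ are the words read between $b(n)$ and $kL$.

\begin{claim}\label{cl-geometry}
Consider two $n$-close paths with $d_n\le1$. Let $b=b(n)$ and $j=n-b$, and let $(I,J)$ be the words read between $b$ and $n$.
\begin{enumerate}
\item[(a)] Within distance $O(2^{-j})$ of $x_b$, both $u_b'$ and $\tilde u_b'$ equal $u_b'(x_b)(1+O(\varsigma))$. The same holds for $v_b'$ and $\tilde v_b'$ near $y_b$.
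\item[(b)] $\tilde G_n(y_n)-G_n(y_n)=o(\Delta_n)$.
\item[(c)] $\tilde G_b^{(i)}(y_b)-G_b^{(i)}(y_b)=o(1)$ for $0\le i\le3$.
\item[(d)] There is a polynomial $\Pi$ of degree at most three, with
\[
\sup_{[0,1]}|\Pi|\le Cd_n+o(1),\qquad\sup_{[0,1]}|\Pi'|\ge cd_n-o(1),
\]
and with the following property. Continue $g_n$ and $\tilde g_n$ to a time $n'\ge n$ by the same arbitrary steps, reading the words $(I^+,J^+)$. Then the resulting shapes are within distance $O(\varsigma)$, and
\[
\tilde t_{n'}=t_{n'}(1+O(\varsigma))+\Delta_{n'}\big(\Pi(\hat h_J(h_{J^+}(0)))+o(1)\big).
\]
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-geometry}]
On the region in (a), the derivatives vary by $O(2^{-j})=O(\varsigma)$. Also $|\tilde u_{kL}|/|u_{kL}|=1+O(\varsigma)$ is the ratio of the averages of $\tilde u_b'$ and $u_b'$ over a common interval in this region. This gives (a). In particular, $\tilde u_n'=u_n'(1+O(\varsigma))$. By \eqref{eq-value}, the difference in (b) is therefore $O(2^{n-kL}\varsigma)=O(2^{-k_1L}\Delta_n)$.

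The function $D=\tilde G_b-G_b$ is defined and bounded in $C^4$ on $h_J([0,1])$. Put
\[
\hat D(z)=u_b'(x_b)\,2^j\Delta_n^{-1}D\big(h_J(0)+|h_J|z\big),\qquad z\in[0,1],
\]
and let $\Pi$ be its Taylor polynomial of degree three at $\hat h_J(y_n)$. By \eqref{eq-lag}, $|\hat D^{(4)}|\le C2^{-3j}/\Delta_n=o(1)$, so $\hat D=\Pi+o(1)$ on $[0,1]$. By \eqref{eq-conj}, near $y_n$,
\[
\hat D\circ\hat h_J=u_b'(x_b)\,2^j|f_I|\,\Delta_n^{-1}\big(\hat f_I\circ\tilde G_n-\hat f_I\circ G_n\big).
\]
The maps $\hat f_I,\hat h_J$ and their inverses are bounded in $C^4$, so they act in a bi-Lipschitz way on bounded sets of $3$-jets. Together with (b), this gives the two bounds on $\Pi$. It also gives $|D^{(i)}(y_b)|\le C2^{(i-1)j}\Delta_n$ for $i\le3$, and (c) follows from \eqref{eq-lag}.

The statement about shapes in (d) follows from (a). Finally, put $\bar x=f_{II^+}(0)$ and $\bar y=h_{JJ^+}(0)$. Then
\[
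t_{n'}=2^{n'-b}\int_{\bar x}^{G_b(\bar y)}u_b',\qquad\tilde t_{n'}=2^{n'-b}\int_{\bar x}^{G_b(\bar y)+D(\bar y)}\tilde u_b' .
\]
All endpoints are within $O(2^{-j})$ of $x_b$, so (a) gives the formula in (d).
\end{proof}

Suppose that two paths in an $n$-bundle make the same step between $n-1$ and $n$. By \eqref{eq-conj} and Claim \ref{cl-geometry}(b), $d_{n-1}\le C_*\eta$ for a constant $C_*$. The next claim says that this loss is recovered at once, except at bad times.

\begin{claim}\label{cl-gap}
If two paths are $n$-close with $d_n\le C_*\eta$, and $n$ is bad for neither, then $d_n\le\eta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-gap}]
Run the chain afresh from $g_n$ and from $\tilde g_n$. We couple the two continuations so that they make the same steps, or are killed together, with probability $1-o(1)$. As long as the steps agree, Claim \ref{cl-geometry}(d) shows that up to time $kL$ the configurations are within distance $O(2^{-k_1L})$. So the blocks of $P$ can be coupled, by (G1) and \eqref{eq-lip}. A block of $Q$ ends with $|t|>L$ with probability at most $2^Le^{-L}$, and we discard this event. At the start of each block of $Q$, the shapes then differ by $O(\varsigma)$, and the translations differ by $O(L\varsigma+r2^{-L})=o(2^{-L})$. So these blocks can be coupled too, by \eqref{eq-lip} and the remark following it.

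Let $J_l$ be the $\Psi$-word read in the first $l$ steps, and put $V=\Pi(\hat h_J(h_{J_l}(0)))$. If $\eta$ is small, then $|V|\le\eps/4$. Claim \ref{cl-geometry}(d) with $n'=n_*$ and the hypotheses on $\psi$ give
\[
\E|\tilde U(0)-U(V)|\le C2^{-l}+o(1)\le\delta .
\]
Hence $\E|V-V^*|\le56\delta/\eps$ by Lemma \ref{lem-drift}(2).

For any number $z$, factoring $\Pi-z$ shows that the set
\[
\{y\in[0,1]:\ |\Pi(\hat h_J(y))-z|<c\,8^{-m}\sup|\Pi'|\}
\]
is covered by three intervals of length $2^{-m}$. By Lemma \ref{lem-good}(2), $\E|V-V^*|\ge c\,8^{-m}d_n-o(1)$. So $d_n\le\eta$ if $\delta$ is small in terms of $\eps$, $m$ and $\eta$.
\end{proof}

\begin{claim}\label{cl-digits}
Consider an $n$-bundle which contains a path for which $b=b(n)$ is good. The pairs $(\tilde I,\tilde J)$ read between $b-m$ and $b$ by the paths of the bundle satisfy $\sum p_{\tilde I}q_{\tilde J}\le2^{-(1+\kappa)m}$.
\end{claim}

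\begin{proof}[Proof of Claim \ref{cl-digits}]
Let $\rho=2^{-m}$, and let $I,J,x,y,\lambda$ be the data which define $\Theta_b$ for that path. For every path of the bundle, $\tilde G_b(y_b)$, $y_b$ and $\tilde G_b'(y_b)$ are within $O(\rho^3)$ of $x$, $y$ and $\lambda$. This follows from \eqref{eq-value} and Claim \ref{cl-geometry}(c). Applying \eqref{eq-chain} to $\tilde G_{b-m}\circ h_{\tilde J}=f_{\tilde I}\circ\tilde G_b$ gives
\[
N\tilde G_b(y_b)=\Lambda_1(\tilde I,\tilde J)+O(\rho),\qquad S\tilde G_b(y_b)=\Lambda_2(\tilde I,\tilde J)+O(\rho^2).
\]
By Claim \ref{cl-geometry}(c), the left sides vary by $o(1)$ over the bundle. So for large $m$ each $(\tilde I,\tilde J)$ is counted with its full weight in $\Omega(I,J,x,y,\lambda)$. By (G3), this is less than $\rho^{1+\kappa}$.
\end{proof}

\noindent\emph{Counting.} Fix all the thresholds and the set of bad times, and consider the paths in $\mathcal A$ with these data. They are covered by $n_0$-bundles of total weight at most $2^{CL}$. Indeed, $g_{kL}$ lies in one of $2^{CL}$ sets of diameter $\varsigma$, the three derivatives lie in one of $C(\eta\Delta_{n_0})^{-3}\le2^{CL}$ cubes of side $\eta\Delta_{n_0}$, and the possible words have bounded total weight. Here $C$ does not depend on $k$.

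For $n=n_0,\dots,n_1+1$, we split each $n$-bundle into $(n-1)$-bundles in three stages.
\begin{enumerate}
\item If $b(n-1)=b(n)-m$, split according to the words read between these two times. This multiplies the total weight by at most $C$. If $b(n)$ is not bad, it multiplies it by at most $2^{-(1+\kappa)m}$, by Claim \ref{cl-digits}.
\item Split according to the step between $n-1$ and $n$. There are at most $C$ parts. If $n-1$ is not bad, there is only one. Indeed, by Claim \ref{cl-geometry}(a) the lengths which are compared with $\omega_{n-1}$ agree up to $O(\varsigma)$ throughout the bundle, and (G4) applies.
\item Any two paths in a part are now $(n-1)$-close with $d_{n-1}\le C_*\eta$. Split the part into at most $C$ bundles. If $n-1$ is not bad, no splitting is needed, by Claim \ref{cl-gap}.
\end{enumerate}
The first stage occurs $(b(n_0)-b(n_1))/m$ times, and $kL-b(n_0)\le CL$. The bad times cost a factor of at most $C^{\eps_0kL}$ in total. We choose $\eps_0$ so small that this factor, multiplied by the number of possible sets of bad times, is at most $2^{\kappa kL/4}$. Write $b=b(n_1)$. We have shown that for each choice of thresholds, the words read between $b$ and $kL$ by the paths in $\mathcal A$ belong to a list of total weight at most
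\[
2^{CL+\kappa kL/4-(1+\kappa)(kL-b)} .
\]

In the free process, given the thresholds and the letters read up to time $b$, the remaining letters are independent with the original laws. The product of the densities of the blocks completed by time $b$ has expectation at most one. The product of the other block densities is at most $C^k2^{kL-b+L}$. Since $kL-b\ge kL/2$, we conclude that
\[
\PP(\mathcal A)\le C^k\,2^{CL-\kappa kL/4}.
\]
If $k$ was chosen large enough, independently of $\eps$, this is $o(1)$. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-recurrent}]
Fix $\eps_0$ and $k$ as in Proposition \ref{prop-smooth}. This also fixes $c_1$. Put $k'=k+k_1$, $\varphi=\min\{1,L\cE\}$ and $B=\{\varphi=1\}$. We apply Lemma \ref{lem-poisson} to the measure $\psi\mapsto P^kQ^{k_1}\psi(g)$, with $\nu=r_0=2^{-c_1L/3}$ and $r_1=2^{-k_1L}$. By \eqref{eq-error}, $\int\varphi\,dt\le\nu r_0$. By \eqref{eq-lip}, $\varphi_{r_1}\ge1/4$ on $B$, and $\psi_r$ is Lipschitz in the shapes with constant $CL2^{(k_1-1)L}/\nu\le2^{k_1L}$. So Proposition \ref{prop-smooth} applies to $\psi_r$, and
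\[
P^{k'}1_B\le C^{k_1}P^kQ^{k_1}1_B\le C\eps/c_1+o(1)\le\frac1{8k'}
\]
everywhere, if $\eps$ is small.

Every block of $P$ ends in $\{H_0>0\}$, and on this set $1-\xi\le1_B$. Hence the survival probability $R=P^{k'}1$ satisfies
\begin{equation}\label{eq-survival}
P^{k'}(1-R)=\sum_{i=0}^{k'-1}P^iP^{k'}(1-\xi)\le\frac18 .
\end{equation}
Put $n=k'L$ and $\cR=\{R\ge2/3\}$. On $\cR$ we have $\xi>0$, so $|t|\le2$. Since $R$ is Lipschitz, there is $\eps_*>0$ such that $R\ge1/2$ within distance $\eps_*$ of $\cR$.

Suppose that $R(g)\ge1/2$. By \eqref{eq-survival}, the chain is alive and outside $\cR$ at time $n$ with probability at most $3/8$. So it lies in $\cR$ with probability at least $1/8$. Given $I_n$, the condition $|t_n|\le2$ confines $h_{J_n}(0)$ to an interval of length $C2^{-n}$. By \eqref{eq-frostman}, each value of $I_n$ therefore has probability at most $C^{k'}2^{-\sigma n}$. The intervals $f_I([0,1])$ with $I\in\cW_n$ have comparable lengths and bounded overlap, so (2) follows for large $L$.

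On $\{H_0>0\}$ we have
\[
1-R=\sum_{i<k'}P^i(1-\xi)\le\sum_{i<k'}C^iT^{iL}\varphi .
\]
For fixed shapes, the right side has integral $o(1)$ in $t$, while $\{H_0>0\}$ has measure at least $c_0$. This proves (1).
\end{proof}

\section{Proofs of the main results}

We first pass from configurations to actual sets. Let $\Phi,\Psi$ satisfy the standing assumptions of Section \ref{sec-prelim}, and let $s,n,\eps_*,\cR$ be as in Proposition \ref{prop-recurrent}. Let $\{\tilde f_i\}$ and $\{\tilde h_j\}$ be within $\eps'$ of $\Phi$ and $\Psi$ in $C^{1+\gamma}$, with attractors $\tilde K$ and $\tilde K'$. Consider pairs
\[
\tilde u=\chi_1\circ\tilde f_I,\qquad\tilde v=\chi_2\circ\tilde h_J,
\]
where $\chi_1,\chi_2$ are $C^1$ functions with positive derivatives on the images of $\tilde f_I,\tilde h_J$, and each $\log\chi_i'$ oscillates by at most $\eps'$. The \emph{shadow} of such a pair is $(|\tilde u|\hat f_I,\ |\tilde v|\hat h_J,\ \tilde v(0)-\tilde u(0))$.

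\begin{lemma}\label{lem-shadow}
If $\eps'$ is small enough, and the shadow is a configuration within distance $\eps_*$ of $\cR$, then $\dim(\tilde u(\tilde K)\cap\tilde v(\tilde K'))\ge s$.
\end{lemma}

\begin{proof}
The function $\log(\tilde f_I'(x)/\tilde f_I'(0))$ is a sum of terms which depend continuously on the system and decay at a uniform geometric rate. So as $\eps'\to0$, the normalizations of $\tilde u,\tilde v$ tend to $\hat f_I,\hat h_J$ in $C^1$, uniformly in $I$ and $J$. Let $(I',J')$ give one of the descendants of the shadow in Proposition \ref{prop-recurrent}(2). Then $(2^n\tilde u\circ\tilde f_{I'},\,2^n\tilde v\circ\tilde h_{J'})$ is a pair of the same form. For small $\eps'$ its shadow is within $\eps_*$ of that descendant. It is a configuration, because the lengths of the descendant lie in $[2a_0,1/2]$.

Iterating, we obtain a tree in which every vertex has $\lceil2^{sn}\rceil$ children. Its $i$th generation consists of disjoint cylinder intervals of $\tilde u(\tilde K)$ of length $\asymp2^{-in}$, each within distance $C2^{-in}$ of $\tilde v(\tilde K')$. The limit set lies in the intersection, and it has dimension at least $s$ by the mass distribution principle.
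\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take a point of $K\times K'$. Choose compositions $f,h$ of maps of $\Phi,\Psi$ whose images are arbitrarily short and contain its two coordinates. Replacing $F(x,y)$ by $F(f(x),h(y))$, we see that it suffices to find one interior point, and we may assume that the partial derivatives have constant signs. After reflecting $\Psi$ and changing the sign of $F$ if necessary, $\partial_xF>0>\partial_yF$. By Lemma \ref{lem-reduce} and affine changes of coordinates, we may impose the standing assumptions, with $\sigma$ as close to $\dim K+\dim K'-1$ as we wish.

Fix $(x_0,y_0)$ in the product of the new attractors, and let $z_0=F(x_0,y_0)$. Near this point the level set $\{F=z\}$ is a graph $x=\chi_z(y)$, where $\chi$ is $C^1$ with positive partial derivatives in $y$ and $z$. For large $j$, choose cylinders $f_I([0,1])\ni x_0$ and $h_J([0,1])\ni y_0$ such that
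\[
\tilde u=2^jf_I,\qquad\tilde v_z=2^j\chi_z\circ h_J
\]
have lengths in $[2a_0,1/2]$ when $z=z_0$. Let $z$ vary within a large fixed multiple of $2^{-j}$ of $z_0$. The translation coordinate of the shadow then covers $[-3,3]$. As $j\to\infty$, the variation of its shapes and the oscillation of $\log\chi_z'$ on $h_J([0,1])$ tend to zero. By Proposition \ref{prop-recurrent}(1), the shadow is within $\eps_*/2$ of $\cR$ for all $z$ in some open interval. By Lemma \ref{lem-shadow}, all these $z$ belong to $F(K\times K')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Apply the previous proof to $F(x,y)=x-y$, with $\sigma>s$. The values $z$ obtained in this way are dense in $K-K'$. For each of them, the construction involves finitely many compositions of the original maps, and $\chi_z$ is the map $y\mapsto f^{-1}(h(y)+z)$ in affine coordinates. A small perturbation of $z$ and of the original systems therefore changes the subsystems little in $C^{1+\gamma}$, changes $\chi_z$ little in $C^1$, and changes the shadow little. So Lemma \ref{lem-shadow} still applies. The intersection of the perturbed sets contains a bi-Lipschitz image of the set which the lemma provides.
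\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-analytic}]
For an analytic system, $N_\theta$ and $S_\theta$ are analytic, since the limits are uniform on a complex neighbourhood of $X$. The attractor is infinite. So if the system is not totally non-linear, all the $N_\theta$ agree on $X$. Solve $Ng=N_\theta$. By \eqref{eq-chain} and \eqref{eq-cocycle}, $N(g\circ f_i)=Ng$, so $g\circ f_i\circ g^{-1}$ is affine for every $i$. Similarly, if the system is not totally non-projective, a solution $g:X\to\mathbb{RP}^1$ of $Sg=S_\theta$ satisfies $g\circ f_i=M_i\circ g$ with $M_i$ M\"obius. Outside cases (1) and (2), Theorem \ref{thm-main} therefore applies, possibly after exchanging the systems.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-julia}]
The set $J_c$ is the attractor of a high iterate of the pair $f_\pm(x)=\pm\sqrt{x-c}$, acting on an interval $X$ slightly larger than its convex hull. We show that this system is totally non-projective. Both maps send $Y=(c,c^2+c)$ into itself, and long compositions send $Y$ into $X$. By \eqref{eq-cocycle}, every $S_\theta$ therefore extends analytically to $Y$. If they all agreed on $J_c$, they would equal a single function $S$ on $Y$, satisfying
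\[
S(x)=\frac3{8(x-c)^2}+\frac{S(\pm\sqrt{x-c})}{4(x-c)}
\]
for both signs. Then $S$ would be even on $(c,-c)$ and unbounded near $c$. This is impossible, because $-c\in Y$.
\end{proof}

\end{document}
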